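\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\Kp}{\mathcal K_+}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The Minkowski Problem for Affine Surface Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $L$ be a convex body in $\R^{n+1}$ whose boundary is $C^\infty$
and has positive Gauss curvature $K$. We call such a body
\emph{smooth}. Its affine surface area
$$\Omega(L)=\int_{\partial L}K^{\frac1{n+2}}\,dS$$
is unchanged by unimodular affine maps, and the first variation of
$\Omega$ is given by Blaschke's affine mean curvature $H$. Let
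$\mu=\mu_L$ be the measure on $\sph^n$ obtained by pushing $H\,dS$
forward by the Gauss map. Then for each convex body $M$ whose
support function $s_M$ is $C^2$,
\begin{equation}\label{variation}
\frac d{dt}\Big|_{t=0^+}\Omega(L+tM)
=\frac{n+1}{n+2}\int_{\sph^n}s_M\,d\mu .
\end{equation}

Differentiating the volume in this way produces the surface area
measure $S_L$. Minkowski, Aleksandrov and Fenchel-Jessen proved that
a finite measure on $\sph^n$ is a surface area measure exactly when
its centroid is the origin and it is not concentrated on a great
subsphere (see \cite{schneider}). In \cite{jerison}, Jerison solved
the corresponding problem for electrostatic capacity. Such Minkowski
problems have since been studied for many other functionals, and
Huang-Yang-Zhang \cite{hyz} give a survey.

Here we solve the existence problem for affine surface area. We know
of no earlier result on it for $n\ge2$, even for smooth data. Since
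$\mu$ may be singular, we must allow bodies which are not smooth.
The functional $\Omega$ extends to all convex bodies
\cite{leichtweiss86,lutwak,hug}, and so (\ref{variation}) still has
a meaning. Let $\Kp$ be the set of convex bodies which are Hausdorff
limits of smooth bodies with $H\ge0$. We will see that each
$L\in\Kp$ satisfies (\ref{variation}) for a unique measure
$\mu_L\ge0$.

\begin{thm}\label{main}
Let $n\ge2$. A finite Borel measure $\mu$ on $\sph^n$ is the first
variation of affine surface area at some body $L\in\Kp$ if and only
if its centroid is the origin and it is not concentrated on a great
subsphere. If $\mu$ also has a smooth positive density, then $L$ can
be chosen to be smooth.
\end{thm}

For $\mu=\psi\,du$, the problem is the fourth order equation
$H=\psi K$. We solve it by degree theory, and reach a general
measure by approximation. The main difficulty is in taking the
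limit. The surface area measure depends continuously on the body,
but $\mu_L$ does not. Even $\Omega$ is only upper semicontinuous
\cite{lutwak}, and it vanishes on the dense set of polytopes. We
show that the sign condition $H\ge0$ restores continuity.

\begin{thm}\label{compactness}
Let $L_j$ be smooth bodies with $H\ge0$ which converge to a convex
body $L$ in the Hausdorff metric. Then the support functions
converge strongly in $W^{2,1}(\sph^n)$,
$\Omega(L_j)\to\Omega(L)>0$, and $\mu_{L_j}$ converges weakly to a
measure $\mu_L$ for which (\ref{variation}) holds.
\end{thm}

Theorem \ref{compactness} comes from an integral estimate for the
cubic form, which depends only on the radii of an inscribed and a
circumscribed ball. The use of the cubic form in Monge-Amp\`ere
equations goes back to Calabi \cite{calabi}. Andrews
\cite{andrews96} found a pointwise bound for it along the affine
normal flow which is independent of the initial data, and
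Loftin-Tsui \cite{loftin-tsui} carried that bound over to limits of
smooth compact hypersurfaces. Our estimate is derived from the
second order inequality for the logarithm of the Euclidean mean
curvature. As in the work of Chen-He \cite{chen-he} and Chen-Cheng
\cite{chen-cheng} in K\"ahler geometry, the Laplacian of $\log K$ is
integrated by parts.

The hypothesis $H\ge0$ enters through a quotient which Tso
\cite{tso} and Andrews \cite{andrews00} used to bound the speed of
Gauss curvature flows. The maximum principle applied to this
quotient bounds $K$ from above. Integrating the same equation gives
an inequality much like the stability inequality for a minimal
hypersurface. We combine it with the cubic form estimate in the
manner of Schoen-Simon-Yau \cite{ssy}, and obtain a uniform
$W^{2,p}$ bound on the support function for some $p>1$. For
Monge-Amp\`ere equations whose right side is bounded away from zero
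and infinity, interior bounds of this kind are due to De
Philippis-Figalli-Savin \cite{dfs} and Schmidt \cite{schmidt}. In
our setting the determinant is bounded on one side only.

The affine mean curvature equation has mostly been studied for
graphs. Trudinger-Wang \cite{tw05,tw08} treat it as a Monge-Amp\`ere
equation coupled to its linearization, and we use their method for
higher regularity. For $n=1$, our problem is solved by Petty's
curvature image construction \cite{petty}, which consists of two
successive classical Minkowski problems. In higher dimensions that
construction prescribes the affine Gauss-Kronecker curvature in
place of $H$. Ablondi \cite{ablondi} has recently studied a
different affine invariant Minkowski problem, of second order, for
unbounded convex domains with a group action.

It is worth comparing Theorem \ref{main} with its Euclidean
counterpart. If $H$ is replaced by the Euclidean mean curvature, one
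obtains the Christoffel-Minkowski problem for the area measure of
order $n-1$. For $n\ge2$ Minkowski's two conditions are then not
sufficient, since such a measure cannot have an atom. Guan-Ma
\cite{guan-ma} solve that problem under an additional convexity
assumption on the density. In the affine problem no additional
assumption is needed, and measures with finite support are allowed.

We do not prove uniqueness, except when the density is constant
(Proposition \ref{round}). This question is related to that of the
uniqueness of the convex subset of largest affine surface area in a
given body, for which see B\'ar\'any \cite{barany} and
Sheng-Trudinger-Wang \cite{stw}.

Sections \ref{support-sec} and \ref{structure-sec} collect the
formulas we need. The two basic estimates are proved in Sections
\ref{tso-sec} and \ref{cubic-sec}, and in Section \ref{limit-sec} we
use them to pass to the limit in the curvature. Section
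\ref{shape-sec} bounds the size and shape of a body in terms of its
measure, and Section \ref{smooth-sec} treats smooth densities. In
Section \ref{final-sec} we prove the two theorems, and show that
$\mu_L$ is the rate at which the affine normal flow decreases the
surface area measure.

Notation: Throughout, $n\ge2$, and convex bodies are compact with
nonempty interior. $B_r$ is the ball of radius $r$ about the origin,
and $du$ is the standard measure on $\sph^n$. The boundary of a
smooth body is identified with $\sph^n$ by the outward unit normal
$u$, so that $du=K\,dS$. We write $\bar\nabla$ for the connection of
the round sphere, and $\nabla$, $\Delta$ for the connection and
Laplacian of the metric induced on $\partial L$ by the Euclidean
inner product $\langle\cdot,\cdot\rangle$.

\section{The support function}\label{support-sec}

For a function $k$ on $\sph^n$, put $W[k]=\bar\nabla^2k+kI$. Let
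$s(u)=\max_{x\in L}\langle x,u\rangle$ be the support function of a
convex body $L$, and set
$$W=W[s],\qquad f=\det W,\qquad \phi=f^{-\frac1{n+2}}.$$
By Aleksandrov's theorem $W$ exists almost everywhere, and the
affine surface area of a general convex body is
\cite{leichtweiss86,hug}
\begin{equation}\label{omega}
\Omega(L)=\int_{\sph^n}f^{\frac{n+1}{n+2}}\,du .
\end{equation}

Now assume $L$ is smooth. The point of $\partial L$ with normal $u$
is $X=su+\bar\nabla s$, and $dX=W$. The eigenvalues of $W$ are thus
the reciprocals of the principal curvatures $\kappa_i$, and
$f=1/K$. We write
$$\sigma=\sum_i\kappa_i=\tr W^{-1},\qquad
\tau=\sum_i\kappa_i^{-1}=\tr W.$$
If $L\subset B_R$, the monotonicity of quermassintegrals
\cite{schneider} bounds the integral over $\sph^n$ of each
elementary symmetric function of $W$ in terms of $n$ and $R$. In
particular,
\begin{equation}\label{quermass}
\int_{\partial L}(1+\sigma)\,dS\le C(n,R).
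\end{equation}

The affine normal is $\xi=-(\phi u+\bar\nabla\phi)$; see e.g.\
\cite{loftin-tsui}. Hence $d\xi=-W[\phi]$, and the affine shape
operator is $A=W^{-1}W[\phi]$. Its trace is $H$. In terms of the
operator
$$\N k=\tr\left(W^{-1}W[k]\right),$$
we have
\begin{equation}\label{three}
\N1=\sigma,\qquad \N s=n,\qquad \N\phi=H.
\end{equation}
Since $W$ is a Codazzi tensor, its cofactor matrix $fW^{-1}$ is
divergence free. So $f\N$ is symmetric with respect to $du$, and the
measure $d\mu_L=Hf\,du$ satisfies
\begin{equation}\label{weak}
\int k\,d\mu_L=\int\phi f\,\tr\left(W^{-1}W[k]\right)du,
\qquad k\in C^2(\sph^n).
\end{equation}
By (\ref{omega}), the derivative of $\Omega$ along a variation
$\dot s=k$ is $\frac{n+1}{n+2}$ times the right side. This proves
(\ref{variation}) for smooth bodies.

\begin{lem}\label{moments}
If $L$ is smooth and $e$ is a unit vector, then
$$\int u\,d\mu_L=0,\qquad
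\int\langle u,e\rangle\langle X,e\rangle\,d\mu_L
=\frac{n\,\Omega(L)}{n+1},\qquad
\int s\,d\mu_L=n\,\Omega(L).$$
\end{lem}

\begin{proof}
The first formula is (\ref{weak}) for linear $k$, and the third is
(\ref{weak}) for $k=s$. For the second, apply the map
$x\mapsto x+t\langle x,e\rangle e$ to $L$. It multiplies $\Omega$ by
$(1+t)^{n/(n+2)}$, and at $t=0$ the variation of the support
function is $\langle u,e\rangle\langle X,e\rangle$.
\end{proof}

\section{Structure equations}\label{structure-sec}

Let $L$ be smooth. Denote by $h_{ij}$ the Euclidean second
fundamental form in an orthonormal frame $e_i$, and by $b^{ij}$ its
inverse. The tensor $h_{ijk}=\nabla_kh_{ij}$ is totally symmetric.
For functions $v,w$ on $\partial L$, put
$$(\nabla v,\nabla w)_b=b^{ij}\nabla_iv\nabla_jw,\qquad
\Box v=b^{ij}\nabla_i\nabla_jv .$$
The corresponding norm compares with the induced and the spherical
norms by
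\begin{equation}\label{norms}
|\nabla v|^2\le\sigma|\nabla v|_b^2,\qquad
|\bar\nabla v|^2\le\tau|\nabla v|_b^2 .
\end{equation}
Set
$$\ell=\log\phi=\frac{\log K}{n+2},\qquad dm=\phi^2\,dS,\qquad
\D v=\Box v-n(\nabla\ell,\nabla v)_b .$$
The tensor $Kb^{ij}$ is divergence free and $\phi^2=\phi^{-n}K$, so
\begin{equation}\label{parts}
\int w\,\D v\,dm=-\int(\nabla v,\nabla w)_b\,dm .
\end{equation}
(Up to sign, this is the Dirichlet form of the affine metric
$h_{ij}/\phi$.)

\begin{pro}\label{equations}
Let $\delta$ be a constant, and put $\rho=(s-\delta)/\phi$ and
$q=\frac12|X|^2$. Then
\begin{eqnarray}
\phi\,\D\rho&=&n-\delta\sigma-H\rho,\label{eq-rho}\\
\D\ell&=&|\nabla\ell|_b^2+H/\phi-\sigma,\label{eq-ell}\\
\D q&=&\tau-ns-n(\nabla\ell,\nabla q)_b,\label{eq-q}\\
\Box\sigma&\ge&(n+2)\Delta\ell
+\sum_{i,j,k}\frac{h_{ijk}^2}{\kappa_i\kappa_j},\label{eq-sigma}
\end{eqnarray}
where the last formula is written in a frame of principal
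directions.
\end{pro}

\begin{proof}
We have $\nabla_iu=\sum_kh_{ik}e_k$, and the tangential part of
$\nabla_i\nabla_ju$ is $\sum_kh_{ijk}e_k$. Therefore
$$\bar\nabla_i\bar\nabla_jv=\nabla_i\nabla_jv-b^{kl}h_{ijk}\nabla_lv.$$
The round metric pulls back to $\sum_kh_{ik}h_{kj}$, and $W$,
regarded as a bilinear form, pulls back to $h_{ij}$. Since
$b^{ij}h_{ijk}=\nabla_k\log K$, we find
$$\N v=\Box v-(n+2)(\nabla\ell,\nabla v)_b+\sigma v.$$
The product rule now gives
$$\N(\phi v)=Hv+\phi\,\D v.$$
Take $v=\rho$ and use (\ref{three}) to obtain (\ref{eq-rho}). Take
$v=e^{-\ell}$ to obtain (\ref{eq-ell}). Equation (\ref{eq-q})
follows from $\nabla_i\nabla_jq=\delta_{ij}-sh_{ij}$.

For (\ref{eq-sigma}), contract Simons's identity
$$\Delta h_{ij}=\nabla_i\nabla_j\sigma
+\sigma\sum_kh_{ik}h_{kj}-|h|^2h_{ij}$$
with $b^{ij}$, and use
$$\Delta\log K=b^{ij}\Delta h_{ij}
-\sum_{i,j,k}\frac{h_{ijk}^2}{\kappa_i\kappa_j}.$$
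The two sides of (\ref{eq-sigma}) then differ by
$n|h|^2-\sigma^2\ge0$.
\end{proof}

\section{Tso's Estimate}\label{tso-sec}

In this section we assume that
\begin{equation}\label{standing}
L\mbox{ is smooth},\qquad H\ge0,\qquad B_r\subset L\subset B_R .
\end{equation}
Constants $C$ depend only on $n$, $r$ and $R$. We take $\delta=r/2$,
so that $\delta\le s-\delta\le R$ and $\rho>0$.

The first estimate is an elliptic version of the speed bound of Tso
\cite{tso} and Andrews \cite{andrews00}; see also
\cite{loftin-tsui}.

\begin{pro}\label{tso}
If (\ref{standing}) holds, then
$\phi\le R\,\delta^{-\frac{2n+2}{n+2}}$.
\end{pro}

\begin{proof}
At a minimum point of $\rho$ we have $\D\rho\ge0$, and so
$\sigma\le n/\delta$ by (\ref{eq-rho}). At that point
$K\le(\sigma/n)^n\le\delta^{-n}$, and hence
$\min\rho\ge\delta^{1+\frac n{n+2}}$. Finally
$\phi\le R/\min\rho$.
\end{proof}

In particular,
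\begin{equation}\label{measures}
f\ge C^{-1},\qquad du=\phi^n\,dm\le C\,dm,\qquad dm\le C\,dS.
\end{equation}
The same function $\rho$ gives an integral inequality.

\begin{pro}\label{stability}
If (\ref{standing}) holds, there is $C_1=C_1(n,r,R)$ so that every
smooth function $\chi$ on $\partial L$ satisfies
$$\int\chi^2\left(\sigma+\tau+|\nabla\ell|_b^2\right)dm
\le C_1\int\left(\chi^2+|\nabla\chi|_b^2\right)dm.$$
\end{pro}

\begin{proof}
We treat the three terms in turn. By (\ref{eq-rho}) and
(\ref{parts}),
\begin{eqnarray*}
\int\chi^2\,\frac{\delta\sigma-n}{s-\delta}\,dm
&\le&-\int\frac{\chi^2}{\rho}\,\D\rho\,dm\\
&=&\int\left(2\chi(\nabla\chi,\nabla\log\rho)_b
-\chi^2|\nabla\log\rho|_b^2\right)dm\\
&\le&\int|\nabla\chi|_b^2\,dm.
\end{eqnarray*}
This bounds $\int\chi^2\sigma\,dm$. Next, (\ref{eq-ell}) and $H\ge0$
give
$$\int\chi^2|\nabla\ell|_b^2\,dm\le\int\chi^2\sigma\,dm
-2\int\chi(\nabla\chi,\nabla\ell)_b\,dm,$$
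and so
$$\int\chi^2|\nabla\ell|_b^2\,dm\le2\int\chi^2\sigma\,dm
+4\int|\nabla\chi|_b^2\,dm.$$
Lastly, $|\nabla q|_b\le R\sqrt\tau$, and (\ref{eq-q}) gives
$$\int\chi^2\tau\,dm\le nR\int\chi^2\,dm
+R\int|\chi|\sqrt\tau
\left(n|\chi||\nabla\ell|_b+2|\nabla\chi|_b\right)dm.$$
Young's inequality and the previous bound finish the proof.
\end{proof}

\section{An estimate for the cubic form}\label{cubic-sec}

In a frame of principal directions, define
$$c_{ijk}=\frac{h_{ijk}}{\sqrt{\kappa_i\kappa_j\kappa_k}},\qquad
w_k=\frac{\kappa_k}\sigma,\qquad
P=\sum_{i,j,k}w_k\,c_{ijk}^2 .$$
The tensor $h_{ijk}$ is the cubic form for the Euclidean normal, and
its trace-free part with respect to $h_{ij}$ is proportional to the
affine cubic form. Note that $\sum w_k=1$ and
\begin{equation}\label{traces}
|\nabla\log\sigma|_b^2=\sum_i\Big(\sum_kw_kc_{ikk}\Big)^2,\qquad
(n+2)^2|\nabla\ell|_b^2=\sum_i\Big(\sum_kc_{ikk}\Big)^2 .
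\end{equation}
The symmetry of $c_{ijk}$ improves the Cauchy-Schwarz inequality
between the first of these quantities and $P$.

\begin{lem}\label{algebra}
We have $|\nabla\log\sigma|_b^2\le P$ and
$$P\le(n+1)\left(P-|\nabla\log\sigma|_b^2\right)
+n(n+2)^2|\nabla\ell|_b^2 .$$
\end{lem}

\begin{proof}
Put
$$P_0=\sum_{i,k}w_kc_{ikk}^2,\qquad
P_1=\sum_{j\ne k}w_kc_{jkk}^2,\qquad
P_2=\sum_{j\ne k}w_kc_{jjk}^2 .$$
These are the parts of the sum $P$ with $j=k$, with $i=k\ne j$, and
with $i=j\ne k$. Thus $P_0+P_1+P_2\le P$. By (\ref{traces}) and
Cauchy-Schwarz, $|\nabla\log\sigma|_b^2\le P_0$.

Let $T_k=\sum_jc_{jjk}$. Then
$c_{kkk}^2\le n\big(T_k^2+\sum_{j\ne k}c_{jjk}^2\big)$, and so
$$P_0=P_1+\sum_kw_kc_{kkk}^2\le P_1+nP_2+n|T|^2
\le n(P-P_0)+n|T|^2.$$
Hence $P\le(n+1)(P-P_0)+n|T|^2$, and the lemma follows from
(\ref{traces}).
\end{proof}

The next estimate needs no assumption on $H$.

\begin{pro}\label{cubic}
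There is $C_2=C_2(n)$ so that for every smooth body and every
$\epsilon\in[0,\frac12]$,
$$\int\sigma^{2\epsilon}P\,dm
\le C_2\int\sigma^{2\epsilon}|\nabla\ell|_b^2\,dm.$$
\end{pro}

\begin{proof}
Let $v=\log\sigma$. Dividing (\ref{eq-sigma}) by $\sigma$, we have
$$P-|\nabla v|_b^2\le\D v+n(\nabla\ell,\nabla v)_b
-(n+2)\,\sigma^{-1}\Delta\ell .$$
Multiply by $\sigma^{2\epsilon}$ and integrate against $dm$. The
first term on the right contributes
$-2\epsilon\int\sigma^{2\epsilon}|\nabla v|_b^2\,dm\le0$. For the
last term, integrate by parts with respect to $dS$ and use
(\ref{norms}):
\begin{eqnarray*}
-\int\sigma^{2\epsilon-1}\phi^2\,\Delta\ell\,dS
&=&\int\sigma^{2\epsilon-1}
\big\langle\nabla\ell,\,2\nabla\ell+(2\epsilon-1)\nabla v\big\rangle\,dm\\
&\le&\int\sigma^{2\epsilon}
\left(2|\nabla\ell|_b^2+|\nabla\ell|_b|\nabla v|_b\right)dm.
\end{eqnarray*}
Lemma \ref{algebra} then yields
$$\int\sigma^{2\epsilon}P\,dm\le C(n)\int\sigma^{2\epsilon}
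\left(|\nabla\ell|_b^2+|\nabla\ell|_b\sqrt P\right)dm,$$
and we conclude by Young's inequality.
\end{proof}

Together, Propositions \ref{stability} and \ref{cubic} give higher
integrability.

\begin{cor}\label{higher}
There are $\epsilon\in(0,\frac12]$, $p>1$ and $C$, depending only on
$n$, $r$ and $R$, so that (\ref{standing}) implies
$$\int(1+\sigma^{2\epsilon})(\sigma+\tau+P)\,dm\le C,\qquad
\int\tau^p\,du\le C.$$
\end{cor}

\begin{proof}
Let $\epsilon\in[0,\frac12]$ satisfy $C_1C_2\epsilon^2\le\frac12$,
and take $\chi=\sigma^\epsilon$ in Proposition \ref{stability}. By
Lemma \ref{algebra} and Proposition \ref{cubic},
$$C_1\int|\nabla\chi|_b^2\,dm
\le C_1\epsilon^2\int\sigma^{2\epsilon}P\,dm
\le\frac12\int\sigma^{2\epsilon}|\nabla\ell|_b^2\,dm.$$
Therefore, by (\ref{measures}) and (\ref{quermass}),
$$\int\sigma^{2\epsilon}
\left(\sigma+\tau+\tfrac12|\nabla\ell|_b^2\right)dm
\le C_1\int\sigma^{2\epsilon}\,dm\le C\int(1+\sigma)\,dS\le C.$$
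Proposition \ref{cubic} now bounds $\int\sigma^{2\epsilon}P\,dm$ as
well. Use this once with $\epsilon=0$ and once with a fixed
$\epsilon>0$ to get the first claim.

For the second, let $p=1+\epsilon/n$. Since
$\tau\le n\sigma^{n-1}\phi^{-(n+2)}$ and $(n+2)(p-1)\le n$,
Proposition \ref{tso} gives
$$\tau^{p-1}\phi^n\le C\sigma^{(n-1)(p-1)}\le C(1+\sigma^{2\epsilon}).$$
Thus $\tau^p\,du\le C(1+\sigma^{2\epsilon})\tau\,dm$.
\end{proof}

\section{Convergence of the curvature}\label{limit-sec}

Let $L_j$ be smooth bodies with $H\ge0$ which converge to a convex
body $L$. Place the origin in the interior of $L$. After discarding
finitely many terms, we may assume the $L_j$ satisfy
(\ref{standing}) with the same $r$ and $R$. Quantities belonging to
$L_j$ carry the subscript $j$, and $s_j\to s$ uniformly.

\begin{pro}\label{strong}
The support function $s$ of $L$ lies in $W^{2,p}(\sph^n)$ for some
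$p>1$, and $W_j\to W$ in $L^1(\sph^n)$. Moreover $f\ge C^{-1}$
almost everywhere.
\end{pro}

\begin{proof}
First consider a single body satisfying (\ref{standing}). Regard its
Euclidean shape operator as the $(n+1)\times(n+1)$ matrix
$B=\sum h_{il}\,e_i\otimes e_l$, which equals $W^{-1}$ on $u^\perp$.
In a frame of principal directions,
$$\nabla_kB=\sum_{i,l}h_{ilk}\,e_i\otimes e_l
-\kappa_k^2\,(u\otimes e_k+e_k\otimes u).$$
Therefore
$$|\nabla B|_b^2=\sum_{i,l,k}\kappa_i\kappa_l\,c_{ilk}^2
+2\sum_k\kappa_k^3\le\sigma^2(P+2\sigma).$$
Since $|B|\le\sigma$, Lemma \ref{algebra} shows that the map
$Z=(B/\sigma,\log\sigma)$ satisfies
$|\nabla Z|_b^2\le C(P+\sigma)$. By (\ref{norms}), (\ref{measures})
and Corollary \ref{higher},
$$\int|\bar\nabla Z|\,du\le C\int\sqrt\tau\,\sqrt{P+\sigma}\,dm\le C.$$
Also $|\log\sigma|\le\sigma+\sigma^{-1}\le\sigma+\tau$, so
$\int|Z|\,du\le C$.

The maps $Z_j$ are thus bounded in $W^{1,1}(\sph^n)$, and a
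subsequence converges almost everywhere. Along it, $B_j$ has a
finite limit almost everywhere. Fatou's lemma gives
$\liminf\tau_j<\infty$ almost everywhere, so this limit is
invertible on $u^\perp$, and $W_j$ converges almost everywhere too.
As $W_j$ is bounded in $L^p$, the limit lies in $L^p$ and the
convergence holds in $L^1$.

The limit must be $W[s]$ in the sense of distributions. So
$s\in W^{2,p}$, and its weak Hessian agrees almost everywhere with
its Aleksandrov Hessian. Since the limit does not depend on the
subsequence, the whole sequence converges. The lower bound on $f$
comes from (\ref{measures}).
\end{proof}

\begin{pro}\label{uniform}
The functions $\phi_jf_j$ and $\phi_jf_j\sigma_j$ are uniformly
integrable on $\sph^n$.
\end{pro}

\begin{proof}
By (\ref{quermass}), $\phi_jf_j=f_j^{(n+1)/(n+2)}$ is bounded in
$L^{(n+2)/(n+1)}$. This proves the first claim. For $\Lambda>0$,
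Cauchy-Schwarz and Corollary \ref{higher} give
\begin{eqnarray*}
\int_{\{\sigma_j>\Lambda\}}\phi_jf_j\sigma_j\,du
&=&\int_{\{\sigma_j>\Lambda\}}\phi_j\sigma_j\,dS_j\\
&\le&\left(\int\sigma_j\,dS_j\right)^{\frac12}
\left(\Lambda^{-2\epsilon}\int\sigma_j^{1+2\epsilon}\,dm_j\right)^{\frac12}
\le C\Lambda^{-\epsilon}.
\end{eqnarray*}
So the integral of $\phi_jf_j\sigma_j$ over a measurable set $E$ is
at most $C\Lambda|E|^{1/(n+2)}+C\Lambda^{-\epsilon}$, and the second
claim follows.
\end{proof}

\section{Bounds on the shape}\label{shape-sec}

To apply these estimates we need to control $r$ and $R$ by the
measure.

\begin{pro}\label{shape}
Let $L$ be a smooth body with $H\ge0$. Assume that
$$\mu_L(\sph^n)\le m_1,\qquad
\int|\langle u,e\rangle|\,d\mu_L\ge m_0>0
\quad\mbox{for all }e\in\sph^n.$$
Then a translate of $L$ satisfies (\ref{standing}), with $r$ and $R$
depending only on $n$, $m_0$ and $m_1$.
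\end{pro}

\begin{proof}
Let $D$ be the diameter of $L$, and put the origin at the midpoint
of a chord of length $D$ with direction $e_0$. Then
$\frac D2|\langle u,e_0\rangle|\le s\le D$, and Lemma \ref{moments}
gives
\begin{equation}\label{linear}
\tfrac12m_0D\le n\,\Omega(L)\le m_1D.
\end{equation}
If $L$ has width $w$ in the direction $e$, then
$|\langle X,e\rangle|\le w$. Lemma \ref{moments} now shows
$$m_1w\ge\frac{n\,\Omega(L)}{n+1}\ge\frac{m_0D}{2(n+1)}.$$
All widths of $L$ are therefore comparable to $D$. By John's
theorem, a translate of $D^{-1}L$ lies between $B_{r_0}$ and $B_1$,
with $r_0=r_0(n,m_0,m_1)$.

Dilation preserves the condition $H\ge0$. So (\ref{measures}),
(\ref{quermass}) and (\ref{omega}) show that $\Omega(D^{-1}L)$ is
bounded above and below by positive constants. Thus $\Omega(L)$ is
comparable to $D^{n(n+1)/(n+2)}$. The exponent exceeds $1$, and so
(\ref{linear}) bounds $D$ above and below.
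\end{proof}

\section{Smooth densities}\label{smooth-sec}

Let $\psi$ be a smooth positive function on $\sph^n$ with
$\int u\,\psi\,du=0$. In this section we solve
\begin{equation}\label{pde}
Hf=\psi .
\end{equation}

\begin{lem}\label{lower}
If a smooth body satisfies (\ref{pde}), then
$$K^{\frac{n^2-2}{n(n+2)}}\ge\frac n{\max\psi}.$$
\end{lem}

\begin{proof}
At a minimum point of $\phi$,
$$\psi K=\N\phi\ge\sigma\phi\ge nK^{\frac1n+\frac1{n+2}}.$$
The exponent $1-\frac1n-\frac1{n+2}=\frac{n^2-2}{n(n+2)}$ is
positive, so the bound at this point implies the bound everywhere.
\end{proof}

\begin{pro}\label{round}
A smooth body with $Hf=n$ is a ball of radius $1$.
\end{pro}

\begin{proof}
Lemma \ref{lower} gives $f\le1$, and Lemma \ref{moments} gives
$\Omega(L)=\int s\,du$. Hence
$$\Omega(L)=\frac1n\int\tr W\,du\ge\int f^{\frac1n}\,du
\ge\int f^{\frac{n+1}{n+2}}\,du=\Omega(L).$$
Equality in both places forces $W=I$.
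\end{proof}

We will use three results about a convex function $w$ on a domain in
$\R^n$ which satisfies $0<\lambda\le\det D^2w\le\Lambda$ in the
sense of Aleksandrov.
\begin{enumerate}
\item[(a)] If $w$ agrees with a supporting affine function at more
than one point, the contact set has no extreme point in the domain
(Caffarelli \cite{caffarelli-loc}).
\item[(b)] If $w$ is smooth, $U^{ij}$ is the cofactor matrix of
$D^2w$, and $U^{ij}\partial^2_{ij}\gamma=F$, then for some $\beta>0$
the interior $C^\beta$ norms of $\gamma$ are bounded in terms of
$\sup|\gamma|$ and $\sup|F|$ (Caffarelli-Guti\'errez \cite{cg}; see
\cite{le} for the inhomogeneous equation).
\item[(c)] If $\det D^2w\in C^\beta$ with $0<\beta<1$, then $w$
satisfies interior $C^{2,\beta}$ estimates (Caffarelli
\cite{caffarelli-w2p}).
\end{enumerate}
The constants in (b) and (c) depend also on $n$, $\lambda$,
$\Lambda$, the domains, a Lipschitz bound for $w$, and its modulus
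of strict convexity.

\begin{pro}\label{apriori}
For each $k$, the smooth solutions of (\ref{pde}) satisfy
$\|\ell\|_{C^k(\sph^n)}\le C$, where $C$ depends only on $n$, $k$,
$\min\psi$ and $\|\psi\|_{C^{k}}$.
\end{pro}

\begin{proof}
By Propositions \ref{shape} and \ref{tso} and Lemma \ref{lower}, we
may assume that $B_r\subset L\subset B_R$ and $C^{-1}\le f\le C$.
Extend $s$ and $\phi$ to $\R^{n+1}$ with homogeneity one. In any
orthonormal coordinates, let $w(y)=s(y,-1)$ and
$\gamma(y)=\phi(y,-1)$ for $y\in\R^n$. Since
$\det D^2w=(1+|y|^2)^{-(n+2)/2}f$, equation (\ref{pde}) becomes
\begin{equation}\label{system}
\det D^2w=\gamma^{-(n+2)},\qquad
U^{ij}\partial^2_{ij}\gamma=(1+|y|^2)^{-\frac{n+2}2}\,\psi .
\end{equation}

On each ball in $\R^n$, the modulus of strict convexity of $w$ is
controlled by the bounds above. Otherwise a limit of such functions
would be an entire convex function which is not strictly convex, and
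whose Monge-Amp\`ere measure locally has density between two
positive constants. By (a) it would be affine on a whole line, and
then its Monge-Amp\`ere measure would vanish.

Now (b) bounds $\gamma$ locally in $C^\beta$, and (c) bounds $w$
locally in $C^{2,\beta}$. Both equations in (\ref{system}) are then
uniformly elliptic with H\"older coefficients. Schauder estimates,
applied to them alternately, give the result.
\end{proof}

\begin{thm}\label{smooth-existence}
Equation (\ref{pde}) is satisfied by a smooth body.
\end{thm}

\begin{proof}
Fix $\beta\in(0,1)$, and let
$\psi_t=(1-t)n+t\psi$ for $t\in[0,1]$. We define maps $T_t$ from
$C^{1,\beta}(\sph^n)$ to itself.

Given $v\in C^{1,\beta}$, let $a\in\R^{n+1}$ minimize the strictly
convex, coercive function $\int e^{\langle a,u\rangle-(n+2)v}\,du$.
The integrand then has its centroid at the origin. By Minkowski's
theorem \cite{schneider}, there is a unique support function $s$
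with
\begin{equation}\label{step1}
\det W[s]=e^{\langle a,u\rangle-(n+2)v},\qquad\int u\,s\,du=0 .
\end{equation}
When $v$ stays in a bounded set, so does $a$, and the bodies so
obtained are uniformly bounded. As in the previous proof, (a), (c)
and Schauder theory show that $s$ is bounded in $C^{3,\beta}$ and
$W=W[s]$ is uniformly positive. The kernel of the symmetric elliptic
operator $f\N$ consists of the linear functions \cite{cheng-yau}, so
$s$ depends smoothly on $v$ by the implicit function theorem. Write
$W^{ij}$ for the inverse of $W$, and let $\tilde v=T_tv$ be the
solution of the linear equation
\begin{equation}\label{step2}
W^{ij}\bar\nabla_i\bar\nabla_j\tilde v-\tilde v
=\psi_te^{(n+1)v}-W^{ij}\bar\nabla_iv\bar\nabla_jv-\tr W^{-1}-v .
\end{equation}
Since $\tilde v$ is bounded in $C^{2,\beta}$, $T_t$ is a compact
homotopy.

We claim that the fixed points of $T_t$ are the functions
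$\ell=\log\phi$ of the smooth bodies with $Hf=\psi_t$. Each such
function is a fixed point, with $a=0$. Conversely, if $\tilde v=v$,
then (\ref{step2}) reads $\N e^v=\psi_te^{(n+2)v}$. By (\ref{step1}),
$$f\,\N e^v=\psi_t\,e^{\langle a,u\rangle}.$$
Both the left side and $\psi_t$ are orthogonal to linear functions.
Therefore
$$\int\langle a,u\rangle\left(e^{\langle a,u\rangle}-1\right)\psi_t\,du=0,$$
and so $a=0$. Then $e^v=\phi$ and $Hf=\psi_t$. Smoothness follows by
bootstrapping in (\ref{step1}) and (\ref{step2}).

By Proposition \ref{apriori}, all fixed points lie in one open ball
of $C^{1,\beta}$. The Leray-Schauder degree of $I-T_t$ on this ball
is independent of $t$. By Proposition \ref{round}, the only fixed
point of $T_0$ is $v=0$. Suppose $\eta$ is fixed by the derivative
of $T_0$ at $0$, and let $\eta_1$ be its orthogonal projection onto
the linear functions. The centroid condition shows that the
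variation of $\langle a,u\rangle$ is $(n+2)\eta_1$. So by
(\ref{step1}) the variation of $\tr W^{-1}$ is $(n+2)(\eta-\eta_1)$,
and (\ref{step2}) gives
$$\tr\bar\nabla^2\eta=(n^2-2)\,\eta+(n+2)\,\eta_1 .$$
Multiplying by $\eta$ and integrating, we see $\eta=0$. Thus the
degree is $\pm1$, and $T_1$ has a fixed point.
\end{proof}

\section{Proofs of Theorems}\label{final-sec}

We begin with a more precise form of Theorem \ref{compactness}.

\begin{thm}\label{precise}
For each $L\in\Kp$, there is a unique finite measure $\mu_L\ge0$
satisfying (\ref{variation}) for all convex bodies $M$ with
$s_M\in C^2(\sph^n)$. It is given by (\ref{weak}). If $L_j$ are
smooth bodies with $H\ge0$ converging to $L$, then $s_j\to s$ in
$W^{2,1}(\sph^n)$, $\Omega(L_j)\to\Omega(L)>0$, and
$\mu_{L_j}\to\mu_L$ weakly.
\end{thm}

\begin{proof}
Proposition \ref{strong} gives the convergence of $s_j$ and shows
$\Omega(L)>0$. It also shows that the integrands in (\ref{omega})
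and (\ref{weak}) for $L_j$ converge in measure to those for $L$.
They are bounded in absolute value by $\phi_jf_j$ and
$\|W[k]\|_\infty\,\phi_jf_j\sigma_j$ respectively. By Proposition
\ref{uniform} and Vitali's theorem, $\Omega(L_j)\to\Omega(L)$ and
$$\int k\,d\mu_{L_j}\to\int\phi f\,\tr\left(W^{-1}W[k]\right)du$$
for all $k\in C^2(\sph^n)$. The case $k=1$ bounds the masses of the
nonnegative measures $\mu_{L_j}$. Hence they converge weakly to a
nonnegative measure $\mu_L$ which satisfies (\ref{weak}).

Now let $k=s_M\in C^2$, so that $W[k]$ is bounded and nonnegative.
By (\ref{omega}),
$$\Omega(L+tM)=\int\det\left(W+tW[k]\right)^{\frac{n+1}{n+2}}du.$$
Since $f$ is bounded below, the $t$-derivative of the integrand is
bounded for $t\in[0,1]$ by a linear combination of the elementary
symmetric functions of $W$ of degrees $0,\dots,n-1$. These are
integrable, by Fatou's lemma and the quermassintegral bounds for
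$L_j$. We may therefore differentiate under the integral, and
(\ref{variation}) follows from (\ref{weak}). Every $C^2$ function on
$\sph^n$ is a difference of two such support functions, so
(\ref{variation}) determines the measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L\in\Kp$ be the limit of smooth bodies $L_j\subset B_R$ with
$H\ge0$. For each unit vector $e$, Lemma \ref{moments} gives
$$\int u\,d\mu_{L_j}=0,\qquad
\int|\langle u,e\rangle|\,d\mu_{L_j}\ge\frac{n\,\Omega(L_j)}{(n+1)R}.$$
By Theorem \ref{precise} both relations pass to the limit, and
$\Omega(L)>0$. So the two conditions are necessary.

Conversely, let $\mu$ satisfy the two conditions. If it has a smooth
positive density, Theorem \ref{smooth-existence} applies. In
general, let $\psi_j$ be the solution at time $1/j$ of the heat
equation on $\sph^n$ with initial value $\mu$. Then $\psi_j$ is
smooth, positive and orthogonal to the linear functions, and
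$\psi_j\,du\to\mu$ weakly. Theorem \ref{smooth-existence} provides
smooth bodies $L_j$ with $\mu_{L_j}=\psi_j\,du$.

All these measures have the same mass. The functions
$e\mapsto\int|\langle u,e\rangle|\,\psi_j\,du$ are equicontinuous,
and so they converge uniformly on $\sph^n$ to the positive
continuous function $\int|\langle u,e\rangle|\,d\mu$. By Proposition
\ref{shape}, we may translate the $L_j$ to lie between two fixed
balls $B_r$ and $B_R$. Blaschke's selection theorem gives a
subsequence converging to a body $L\in\Kp$, and Theorem
\ref{precise} shows $\mu_L=\mu$.
\end{proof}

The measure $\mu_L$ can also be read off from the affine normal flow
$\partial_ts=-\phi$. Andrews \cite{andrews00} proved that every
convex body $L$ is the initial value of a unique solution $L(t)$,
which is smooth at positive times before extinction and tends to $L$
as $t\to0$. These solutions obey the comparison principle.

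\begin{thm}
If $L\in\Kp$, then $\left(S_L-S_{L(t)}\right)/t$ converges weakly to
$\mu_L$ as $t\to0^+$. In particular, every measure satisfying the
two conditions of Theorem \ref{main} is the initial rate of decrease
of the surface area measure along some solution of the affine normal
flow.
\end{thm}

\begin{proof}
For smooth solutions we have \cite{andrews96,loftin-tsui}
$$\partial_tH=\frac1{n+2}\,\Delta_{\rm aff}H+|A|^2+\frac{H^2}{n+2},$$
where the Laplacian and the norm are those of the affine metric. So
the flow preserves the condition $H\ge0$.

Let $L_j\to L$ be smooth bodies with $H\ge0$, and let the origin be
interior to $L$. For $\lambda>1$ and large $j$,
$\lambda^{-1}L\subset L_j\subset\lambda L$. The solution starting at
$\lambda L$ is $\lambda L(\lambda^{-(2n+2)/(n+2)}t)$. By comparison,
$L_j(t)\to L(t)$ for each $t$ before extinction, and so
$L(t)\in\Kp$. Theorem \ref{precise} shows first that the smooth
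bodies $L(t)$ have $H\ge0$, and then that $\mu_{L(t)}\to\mu_L$
weakly as $t\to0$.

For $t>0$ we have $\partial_tf=-f\N\phi=-Hf$. Since the surface area
measure is weakly continuous,
$$S_L-S_{L(t)}=\int_0^t\mu_{L(t')}\,dt'.$$
Divide by $t$ and let $t\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ablondi}
A.~Ablondi.
\newblock An affine invariant Minkowski problem.
\newblock arXiv:2605.03791, 2026.

\bibitem{andrews96}
B.~Andrews.
\newblock Contraction of convex hypersurfaces by their affine normal.
\newblock {\em J. Differential Geom.}, 43:207--230, 1996.

\bibitem{andrews00}
B.~Andrews.
\newblock Motion of hypersurfaces by Gauss curvature.
\newblock {\em Pacific J. Math.}, 195:1--34, 2000.

\bibitem{barany}
I.~B\'ar\'any.
\newblock Random points, convex bodies, lattices.
\newblock In {\em Proceedings of the International Congress of
Mathematicians (Beijing, 2002)}. arXiv:math/0304462.

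\bibitem{caffarelli-loc}
L.~A. Caffarelli.
\newblock A localization property of viscosity solutions to the
Monge-Amp\`ere equation and their strict convexity.
\newblock {\em Ann. of Math. (2)}, 131:129--134, 1990.

\bibitem{caffarelli-w2p}
L.~A. Caffarelli.
\newblock Interior $W^{2,p}$ estimates for solutions of the
Monge-Amp\`ere equation.
\newblock {\em Ann. of Math. (2)}, 131:135--150, 1990.

\bibitem{cg}
L.~A. Caffarelli and C.~E. Guti\'errez.
\newblock Properties of the solutions of the linearized
Monge-Amp\`ere equation.
\newblock {\em Amer. J. Math.}, 119:423--465, 1997.

\bibitem{calabi}
E.~Calabi.
\newblock Improper affine hyperspheres of convex type and a
generalization of a theorem by K.~J\"orgens.
\newblock {\em Michigan Math. J.}, 5:105--126, 1958.

\bibitem{chen-cheng}
X.~Chen and J.~Cheng.
\newblock On the constant scalar curvature K\"ahler metrics (I): A
priori estimates.
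\newblock {\em J. Amer. Math. Soc.}, 34:909--936, 2021.

\bibitem{chen-he}
X.~Chen and W.~He.
\newblock The complex Monge-Amp\`ere equation on compact K\"ahler
manifolds.
\newblock {\em Math. Ann.}, 354:1583--1600, 2012.

\bibitem{cheng-yau}
S.-Y. Cheng and S.-T. Yau.
\newblock On the regularity of the solution of the $n$-dimensional
Minkowski problem.
\newblock {\em Comm. Pure Appl. Math.}, 29:495--516, 1976.

\bibitem{dfs}
G.~De~Philippis, A.~Figalli, and O.~Savin.
\newblock A note on interior $W^{2,1+\varepsilon}$ estimates for the
Monge-Amp\`ere equation.
\newblock {\em Math. Ann.}, 357:11--22, 2013.

\bibitem{guan-ma}
P.~Guan and X.-N. Ma.
\newblock The Christoffel-Minkowski problem I: Convexity of solutions
of a Hessian equation.
\newblock {\em Invent. Math.}, 151:553--577, 2003.

\bibitem{hyz}
Y.~Huang, D.~Yang, and G.~Zhang.
\newblock Minkowski problems for geometric measures.
\newblock arXiv:2502.05427, 2025.

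\bibitem{hug}
D.~Hug.
\newblock Contributions to affine surface area.
\newblock {\em Manuscripta Math.}, 91:283--301, 1996.

\bibitem{jerison}
D.~Jerison.
\newblock A Minkowski problem for electrostatic capacity.
\newblock {\em Acta Math.}, 176:1--47, 1996.

\bibitem{le}
N.~Q. Le.
\newblock {\em Analysis of Monge-Amp\`ere Equations}.
\newblock American Mathematical Society, 2024.

\bibitem{leichtweiss86}
K.~Leichtwei\ss.
\newblock Zur Affinoberfl\"ache konvexer K\"orper.
\newblock {\em Manuscripta Math.}, 56:429--464, 1986.

\bibitem{loftin-tsui}
J.~Loftin and M.-P. Tsui.
\newblock Ancient solutions of the affine normal flow.
\newblock {\em J. Differential Geom.}, 78:113--162, 2008.

\bibitem{lutwak}
E.~Lutwak.
\newblock Extended affine surface area.
\newblock {\em Adv. Math.}, 85:39--68, 1991.

\bibitem{petty}
C.~M. Petty.
\newblock Affine isoperimetric problems.
\newblock {\em Ann. New York Acad. Sci.}, 440:113--127, 1985.

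\bibitem{schmidt}
T.~Schmidt.
\newblock $W^{2,1+\varepsilon}$ estimates for the Monge-Amp\`ere
equation.
\newblock {\em Adv. Math.}, 240:672--689, 2013.

\bibitem{schneider}
R.~Schneider.
\newblock {\em Convex Bodies: The Brunn-Minkowski Theory}.
\newblock Cambridge University Press, second edition, 2014.

\bibitem{ssy}
R.~Schoen, L.~Simon, and S.-T. Yau.
\newblock Curvature estimates for minimal hypersurfaces.
\newblock {\em Acta Math.}, 134:275--288, 1975.

\bibitem{stw}
W.~Sheng, N.~S. Trudinger, and X.-J. Wang.
\newblock Enclosed convex hypersurfaces with maximal affine area.
\newblock {\em Math. Z.}, 252:497--510, 2006.

\bibitem{tw05}
N.~S. Trudinger and X.-J. Wang.
\newblock The affine Plateau problem.
\newblock {\em J. Amer. Math. Soc.}, 18:253--289, 2005.

\bibitem{tw08}
N.~S. Trudinger and X.-J. Wang.
\newblock Boundary regularity for the Monge-Amp\`ere and affine
maximal surface equations.
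\newblock {\em Ann. of Math. (2)}, 167:993--1028, 2008.

\bibitem{tso}
K.~Tso.
\newblock Deforming a hypersurface by its Gauss-Kronecker curvature.
\newblock {\em Comm. Pure Appl. Math.}, 38:867--882, 1985.

\end{thebibliography}

\end{document}
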